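\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[a4paper, width=6in, height=9in, centering]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}}

\title[Interior singularities can reach the boundary]{Interior singularities can reach the boundary in the unoriented Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hardt and Simon proved that the singular set of an oriented area-minimizing hypersurface stays away from a smooth boundary. In the unoriented problem, which is the one solved by Allen--Cahn sections of a line bundle, singular points can lie on the boundary, but the known models are smooth in the interior. We prove that for every $k \geq 7$ the cone
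\[\big\{(z,w) \in \C^k \times \C : (z_1^2 + \dots + z_k^2)^2\, \bar w \in [0,\infty)\big\}\]
minimizes area mod~2. Its boundary is the linear subspace $\{w = 0\}$, and it has a plane of interior singular points which runs into that boundary. Hence in every dimension $n \geq 16$ an unoriented minimizer need not have a collar of interior regular points, even along a flat boundary. To our knowledge these are the first singular minimizing boundary cones other than White's cone over the M\"obius band and its Euclidean products.

We also show that these cones are limits of minimizing sections. Finally, we construct a stable section over the punctured plane with three ends, which answers questions of Guaraco--Lynch and of Badran--del~Pino--Guaraco.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma \subset \R^n$ be a smooth submanifold of codimension two, and let $L$ be a flat real line bundle over $X = \R^n \setminus \Gamma$ which is nontrivial on every small loop linking $\Gamma$. A section $u$ of $L$ has Allen--Cahn energy
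\[E_\varepsilon(u) = \int_X \varepsilon \frac{|\nabla u|^2}{2} + \frac{(1-|u|^2)^2}{4\varepsilon}\,dx.\]
Fr\"ohlich and Struwe \cite{FS} proposed to solve Plateau's problem by minimizing $E_\varepsilon$ and letting $\varepsilon \to 0$, and Guaraco and Lynch \cite{GL} carried out this programme. The limiting interface carries no orientation, so the appropriate version of Plateau's problem is Fleming's, in which area is minimized among flat chains mod~2 \cite{Fleming}. Away from $\Gamma$, such a minimizer is smooth outside a set of dimension at most $n-8$ \cite{Federer70}. It is smooth near $\Gamma$ if $n = 3$, or if $\Gamma$ lies in a strictly convex hypersurface \cite{Allard, GL}.

For the oriented problem, Hardt and Simon \cite{HS} showed that no such hypothesis is needed: in every dimension, a minimizing hypersurface has no singular points in a neighbourhood of $\Gamma$. This fails mod~2 as soon as $n = 4$, because an embedded $\mathbb{RP}^2 \subset \R^4$ bounds no smooth hypersurface. White showed that the singular points on $\Gamma$ form a set of dimension at most $n-4$, and conjectured that the cone
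\[\mathbf C := \{(\zeta, w) \in \C \times \C : \zeta^2 \bar w \in [0,\infty)\}\]
over Lawson's M\"obius band \cite{Lawson} is minimizing; see \cite[Section~10]{White}. Guaraco and Parise \cite{GP} recently proved this conjecture. They also showed that half-hyperplanes and the products $\mathbf C \times \R^{n-4}$ are the only minimal cones, in a natural class, which are smooth away from $\Gamma$ and have minimal cylindrical slices. Other possible links in $S^3$ are studied by Bernstein and Ketover \cite{BK}.

As far as we know, the products $\mathbf C \times \R^{n-4}$ are the only singular boundary cones which have been shown to minimize. This leaves two basic questions open. Is White's cone the only model for a boundary singularity? And does a weak form of the Hardt--Simon theorem survive, namely that every singular point close to $\Gamma$ lies on $\Gamma$? We will show that the answer to both is no.

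We first set up the notation. Let $S$ be a rectifiable hypersurface in a Riemannian manifold of dimension $d$, and let $E$ be a set of locally finite perimeter, with reduced boundary $\partial^* E$. We write
\[S + \partial E := S \,\triangle\, \partial^* E\]
for the symmetric difference, which is the sum of the corresponding chains mod~2. We say that $S$ is \emph{minimizing mod~2} if
\begin{equation}\label{minimizing}
\Hm^{d-1}\big((S + \partial E) \cap K\big) \geq \Hm^{d-1}(S \cap K)
\end{equation}
whenever $E$ is bounded and $K$ is a bounded open set containing $\bar E$. It is \emph{uniquely minimizing} if, in addition, equality holds only when $E$ is a null set. Every compactly supported $(n-1)$-cycle mod~2 of finite mass in $\R^n$ is of the form $\partial E$, so in $\R^n$ this is the usual notion.

For $k \geq 2$ and $n = 2k+2$ we identify $\R^n$ with $\C^k \times \C$, and set
\[Q(z) := z_1^2 + \dots + z_k^2, \qquad \Gamma := \{w = 0\}, \qquad \Sigma := \{(z,w) : Q(z)^2 \bar w \in [0,\infty)\}.\]
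For each fixed $w \neq 0$, the corresponding level of $\Sigma$ is a rotated copy of the Simons cone in $\R^{2k}$ \cite{Simons, BDG}. As $w$ travels once around $\Gamma$, this cone returns to itself with its two sides exchanged. The main result of the paper is as follows.

\begin{theorem}\label{main}
Let $k \geq 7$. The cone $\Sigma$ has boundary $\Gamma$ and is uniquely minimizing mod~2. Its singularities are the following.
\begin{enumerate}[(i)]
\item The singular set of $\Sigma \setminus \Gamma$ is the punctured plane $\{z = 0,\ w \neq 0\}$. At each of its points the tangent cone is the product of the Simons cone with $\R^2$.
\item The set of singular points on $\Gamma$ is the complex quadric cone $\{Q = 0\} \times \{0\}$. At each of its nonzero points the tangent cone is congruent to $\mathbf C \times \R^{n-4}$.
\end{enumerate}
\end{theorem}

The origin is thus a boundary point at which interior singularities accumulate, and near which the boundary singular set is not a smooth submanifold. Taking products gives examples in all higher dimensions.

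\begin{corollary}\label{all dimensions}
For every $n \geq 16$ there is a hypersurface in $\R^n$ which is minimizing mod~2, whose boundary is a linear subspace, and whose interior singular set has limit points on the boundary.
\end{corollary}

Theorem~\ref{main} is a consequence of a stronger statement about the cylindrical slices of $\Sigma$. Let $S^1_r$ be the circle of radius $r$, with angular coordinate $\theta$, and define
\[\Sigma_r := \{(z,\theta) \in \C^k \times S^1_r : Q(z)^2 e^{-i\theta} \in [0,\infty)\}.\]
This is a one-sided quotient of the generalized helicoid of Choe and Hoppe \cite{CH}. They proved that it has zero mean curvature, and related minimal cones appear in \cite{LL}. What is new here is that it minimizes area.

\begin{theorem}\label{helicoid}
For $k \geq 7$ and $r > 0$, the hypersurface $\Sigma_r$ is uniquely minimizing mod~2 in the flat manifold $\C^k \times S^1_r$.
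\end{theorem}

In particular, the assumption of interior smoothness in the characterisation of \cite{GP} cannot be dropped, even for minimizing cones.

Some restriction on $k$ is needed. For $k = 2, 3$ the Simons cone in $\R^{2k}$ is unstable, so $\Sigma$ does not minimize. We do not know what happens for $k = 4,5,6$, nor whether $\mathbf C$ is the only singular minimizing boundary cone in $\R^4$. We also stress that our examples are local models: their boundary is a linear subspace, rather than a closed submanifold.

\subsection{Minimizing and stable sections} Since $\Sigma$ minimizes uniquely, it is also detected by the Allen--Cahn energy. Let $B$ be the open unit ball and let $2\sigma$ be the energy of the heteroclinic solution $\tanh(x/\sqrt2)$. We write $\mu_\varepsilon$ for the energy measure of a section $u_\varepsilon$.

\begin{theorem}\label{sections}
Let $k \geq 7$. For each $\varepsilon > 0$ there is a section $u_\varepsilon$ of $L$ over $B \setminus \Gamma$, with $|u_\varepsilon| \leq 1$, which minimizes $E_\varepsilon$ subject to its own values on $\partial B$. As $\varepsilon \to 0$, the measures $\mu_\varepsilon / 2\sigma$ weak*-converge in $B$ to the area measure of $\Sigma$.
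\end{theorem}

Guaraco and Lynch also ask whether their boundary regularity theorem for $n = 3$ extends from minimizing to stable sections, and they expect that it does not. In the plane, Badran, del~Pino and Guaraco \cite{BPG} construct a stable section whose nodal set is a half-line, and ask whether it is the only stable one. Our last result, which is elementary and independent of the others, answers the second question and the local form of the first.

\begin{theorem}\label{stable}
The nontrivial line bundle over $\R^2 \setminus \{0\}$ has a bounded stable critical section for $E_1$ whose nodal set consists of three half-lines meeting at equal angles. Consequently, for $n \geq 3$ and $\Gamma = \R^{n-2}$, there are stable critical sections with locally bounded energy which concentrate, as $\varepsilon \to 0$, on three half-hyperplanes meeting along $\Gamma$.
\end{theorem}

\subsection{Key steps in the proofs} The step from Theorem~\ref{helicoid} to Theorem~\ref{main} is the slicing argument of \cite{GP}: the cone $\Sigma$ meets the cylinders $\{|w| = r\}$ orthogonally. For White's cone the slices are ordinary helicoids, which minimize by a theorem of Ros \cite{Ros}. The work lies in proving the corresponding statement for $\Sigma_r$.

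Two difficulties are present at once. Along the quadric $\{Q = 0\}$, the hypersurface $\Sigma_r$ looks like a helicoid times a Euclidean factor. The helicoid minimizes only because it is one-sided, its two-sided cover being unstable, so there is no hope of finding a calibration. On the other hand, one cannot simply slice $\Sigma_r$ into helicoids and apply Ros's theorem. The natural slices are not orthogonal to $\Sigma_r$, and so they miss part of its area.

We begin by restricting to the complexifications of real $2$-planes in $\R^k$. These slices are orthogonal to $\Sigma_r$, and they reduce Theorem~\ref{helicoid} to a weighted problem in $\C^2 \times S^1_r$, with weight $(|\zeta_1|^2 - |\zeta_2|^2)^{k-2}$. This is done in Section~\ref{section cone}.

The weighted problem is solved in Section~\ref{section model}, by sharing the area of a competitor among four families of slices. The first consists of three-dimensional slices in which our hypersurface is an exact helicoid. We bend these in the direction in which the weight grows, so that they use up less and less of the weight as they move away from the axis. The part of the normal vector which they miss is recovered by three families of curves, each meeting our hypersurface exactly once. One is a family of circles. The other two consist of curves which escape to infinity at both ends, as in Lawlor's curvature criterion \cite{Lawlor91}; for the use of curved slices more generally, see \cite{Lawlor98}. Each family yields an integrand which our hypersurface minimizes. The Cauchy--Schwarz inequality and an explicit estimate for a $2 \times 2$ matrix show that the four integrands add up to at most the weighted area, with equality on our hypersurface. This estimate is where the assumption $k \geq 7$ enters.

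Theorems~\ref{sections} and \ref{stable} are proven in Sections~\ref{section minimizing} and \ref{section stable}.

\section{The cone and its slices}\label{section prelim}

\subsection{The singular set} We start with the assertions of Theorem~\ref{main} which do not involve minimization. The set $\mathbf S := \{\im Q = 0\} \subset \C^k$ is given by $\re z \cdot \im z = 0$, so it is congruent to the Simons cone. The cone $\Sigma$ is the image of the map
\begin{equation}\label{parametrisation}
\mathbf S \times [0,\infty) \times [0,2\pi] \to \C^k \times \C, \qquad (z, \rho, \tau) \mapsto (e^{i\tau} z, \rho e^{4i\tau}).
\end{equation}
In particular, every bounded part of $\Sigma$ lies in a Lipschitz image of a compact subset of $\R^{n-1}$.

\begin{lemma}\label{structure}
For every $k \geq 2$, the boundary of $\Sigma$ mod~2 is $\Gamma$, and statements (i) and (ii) of Theorem~\ref{main} hold.
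\end{lemma}

\begin{proof}
Near a point with $w \neq 0$, choose a branch of $\theta = \arg w$. The local diffeomorphism $(z,w) \mapsto (e^{-i\theta/4} z, w)$ carries $\Sigma$ to $\mathbf S \times \C$, and its differential is an isometry where $z = 0$. This gives (i).

Near a point $(z_0, 0)$ with $Q(z_0) \neq 0$, we have $\Sigma = \{(z, \rho\, Q^2/|Q|^2) : \rho \geq 0\}$, which is a smooth hypersurface with boundary $\Gamma$. If $Q(z_0) = 0$ and $z_0 \neq 0$, then a positive multiple of $Q$ is the first function in a system of holomorphic coordinates near $z_0$ whose differential at $z_0$ is unitary. In these coordinates $\Sigma$ is $\mathbf C \times \R^{n-4}$. Since the singular set is closed, (ii) follows.

The boundary of $\mathbf C$ mod~2 is the plane $\{w = 0\}$, and $\mathbf S$ has no boundary. The local descriptions above therefore show that $\partial \Sigma = \Gamma$ away from the origin. The origin contributes nothing, because $\Hm^{n-2}(\Sigma \cap \partial B_\rho) \to 0$ as $\rho \to 0$.
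\end{proof}

\subsection{Slicing} Let $F : U \to Y$ be a smooth submersion of Riemannian manifolds, where $U$ has dimension $d$ and the fibres $U_y$ have dimension $l \geq 1$. Let $JF$ be its Jacobian. If $T \subset U$ is a rectifiable hypersurface with unit normal $\nu$, we write $\nu^\top$ for the component of $\nu$ tangent to the fibres. The coarea formula \cite[3.2.22]{Federer69} states that, for Borel functions $g \geq 0$,
\begin{equation}\label{coarea}
\int_Y \int_{T \cap U_y} g \, d\Hm^{l-1} dy = \int_T g \, JF \, |\nu^\top| \, d\Hm^{d-1}.
\end{equation}
If $E$ has locally finite perimeter in $U$, then for almost every $y$ the set $E_y := E \cap U_y$ has locally finite perimeter in $U_y$, and
\begin{equation}\label{slice}
(S + \partial E) \cap U_y = (S \cap U_y) + \partial E_y
\end{equation}
up to an $\Hm^{l-1}$-null set. This follows from the slicing theory of \cite[4.3]{Federer69}, applied to the current defined by $E$.

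We will use two sources of minimizing slices. The first is parity. Suppose that $U_y$ is a circle or an open interval, that $E_y$ is relatively compact in $U_y$, and that $S$ meets $U_y$ exactly once. Then $\partial^* E_y$ has an even number of points, so for every set $K \supset \bar E$ we have
\begin{equation}\label{parity}
\#\big((S + \partial E) \cap U_y \cap K\big) \geq \#(S \cap U_y \cap K).
\end{equation}
The second is Ros's theorem \cite[Theorem~13]{Ros}. The version for flat chains which we state is given in \cite[Section~3]{GP}.

\begin{theorem}[Ros]\label{Ros}
For every $r > 0$, the one-sided helicoid
\[\{(\zeta, \theta) \in \C \times S^1_r : \zeta^2 e^{-i\theta} \in [0,\infty)\}\]
is minimizing mod~2 in $\C \times S^1_r$.
\end{theorem}

\section{A weighted problem in five dimensions}\label{section model}

Throughout this section we fix $r > 0$ and a real number $p \geq 6$; later we take $p = k-1$. Consider the domain and hypersurface
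\[\Omega := \{(\zeta_1, \zeta_2, \theta) \in \C^2 \times S^1_r : |\zeta_2| < |\zeta_1|\}, \qquad S := \Omega \cap \{(\zeta_1\zeta_2)^2 e^{-i\theta} \in [0,\infty)\},\]
and the weight
\[m := (|\zeta_1|^2 - |\zeta_2|^2)^{p-1}.\]

\begin{proposition}\label{model}
Let $E \subset \Omega$ be bounded and have locally finite perimeter in $\Omega$. Let $K \subset \C^2 \times S^1_r$ be a bounded open set containing $\bar E$, and set $T := S + \partial E \subset \Omega$. Then
\[\int_{T \cap K} m \, d\Hm^4 \geq \int_{S \cap K} m \, d\Hm^4,\]
with equality only if $E$ is a null set.
\end{proposition}

Note that $E$ is allowed to reach $\partial \Omega$. We keep $E$, $K$ and $T$ fixed for the rest of the section.

\subsection{The four integrands} The axis $\{\zeta_2 = 0\}$ is $\Hm^4$-null, so we may ignore it in integrals over $S$ and $T$. Away from the axis we write
\[\zeta_1 = a e^{i\psi_1}, \qquad \zeta_2 = b e^{i\psi_2}, \qquad t := b/a \in (0,1),\]
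and we let $\Theta \in (-\pi, \pi]$ be equal to $\theta - 2\psi_1 - 2\psi_2$ modulo $2\pi$. In this region $S = \{\Theta = 0\}$. The components of a vector $\nu$ in the orthonormal frame
\[\partial_a, \qquad \partial_b, \qquad a^{-1}\partial_{\psi_1}, \qquad b^{-1} \partial_{\psi_2}, \qquad r^{-1}\partial_\theta\]
will be denoted $\nu_a, \nu_b, \nu_1, \nu_2, \nu_3$. Define
\[\ell := |\nabla \Theta|^{-1} = \Big(\frac{4}{a^2} + \frac{4}{b^2} + \frac{1}{r^2}\Big)^{-1/2}, \qquad N := \ell\, \nabla \Theta.\]
Then $N$ is a unit vector field which is normal to $S$, and
\[N_a = N_b = 0, \qquad N_1 = -\frac{2\ell}{a}, \qquad N_2 = -\frac{2\ell}{b}, \qquad N_3 = \frac{\ell}{r}.\]
We also need the functions
\[\kappa := (1-t^2)^p(1+t^2), \qquad s := \frac{2t}{1+t^2}, \qquad \chi := \frac{\kappa}{(N_2^2 + N_3^2)^{1/2}}.\]
The function $\chi$ is the share of the directions $\partial_{\psi_2}$ and $\partial_\theta$ which will be assigned to the helicoidal slices. By a \emph{dilation} we mean a map $(\zeta_1, \zeta_2, \theta) \mapsto (\lambda \zeta_1, \lambda \zeta_2, \theta)$ with $\lambda > 0$.

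\begin{lemma}\label{chi}
We have $\chi > 0$ and
\begin{equation}\label{chi bounds}
\tfrac92\, \chi\, t^2 \leq 1 - \chi \leq p\,t^2.
\end{equation}
Moreover, $\ell$ and $1-\chi$ are nondecreasing in $\lambda$ along every orbit of the dilations.
\end{lemma}

\begin{proof}
Since $(N_2^2 + N_3^2)^{-1} = 1 + N_1^2/(N_2^2 + N_3^2)$, we have
\[\chi = \kappa\, \bigg(1 + \frac{t^2}{1 + b^2/(4r^2)}\bigg)^{1/2}.\]
Dilations preserve $t$, so the monotonicity of $\chi$ can be read off from this formula. That of $\ell$ is clear. The formula also gives $\chi \geq (1-t^2)^p \geq 1 - pt^2$, and
\[\chi \leq (1-t^2)^p(1+t^2)^{3/2} \leq (1-t^2)^{p-3/2}.\]
Hence $\chi^{-1} \geq 1 + (p - \frac32)t^2 \geq 1 + \frac92 t^2$, which is the first inequality in \eqref{chi bounds}.
\end{proof}

For a unit vector $\nu$, set
\begin{align*}
A_0 &:= \big((s\nu_a + \nu_b)^2 + \nu_2^2 + \nu_3^2\big)^{1/2}, \\
A_1 &:= \Big|\nu_1 \cos\tfrac{\Theta}{2} - \frac{a\nu_a + b\nu_b}{2pa}\, \sin\tfrac{\Theta}{2}\Big|,\\
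A_2 &:= \Big|\nu_2 \cos\tfrac{\Theta}{2} - \frac{a\nu_a + b\nu_b}{2pb}\, \sin\tfrac{\Theta}{2}\Big|,\\
A_3 &:= |\nu_3|.
\end{align*}
When $\Theta = 0$ and $\nu = \pm N$, these reduce to
\[B_0 := (N_2^2 + N_3^2)^{1/2}, \qquad B_j := |N_j| \quad (j = 1,2,3).\]
We regard the $B_j$ as functions of $(a,b)$, defined whether or not $\Theta = 0$. Our four integrands are
\[I_j := m\, c_j B_j A_j, \qquad (c_0, c_1, c_2, c_3) := (\chi,\ 1,\ 1-\chi,\ 1-\chi).\]
They are nonnegative by Lemma~\ref{chi}, and they are even in $\nu$. When we integrate $I_j$ over a hypersurface, $\nu$ is understood to be its unit normal.

\begin{lemma}\label{pointwise}
At every point off the axis, and for every unit vector $\nu$,
\[I_0 + I_1 + I_2 + I_3 \leq m.\]
Equality holds if $\Theta = 0$ and $\nu = \pm N$. Conversely, equality implies $\Theta = 0$.
\end{lemma}

\begin{proof}
We have $\sum_j c_j B_j^2 = N_1^2 + N_2^2 + N_3^2 = 1$. This proves that equality holds in the stated case. It also shows, by the Cauchy--Schwarz inequality, that
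\begin{equation}\label{CS}
\sum_j I_j \leq m \Big(\sum_j c_j A_j^2\Big)^{1/2}.
\end{equation}
A second application of Cauchy--Schwarz gives
\[A_1^2 \leq \nu_1^2 + \frac{(\nu_a + t\nu_b)^2}{4p^2}, \qquad A_2^2 \leq \nu_2^2 + \frac{(\nu_a + t\nu_b)^2}{4p^2t^2}.\]
Therefore
\begin{equation}\label{sum of squares}
\sum_j c_j A_j^2 \leq \nu_1^2 + \nu_2^2 + \nu_3^2 + R, \qquad R := \chi (s\nu_a + \nu_b)^2 + \beta(\nu_a + t\nu_b)^2,
\end{equation}
where, by \eqref{chi bounds} and $p \geq 6$,
\[\beta := \frac{1}{4p^2}\Big(1 + \frac{1-\chi}{t^2}\Big) \leq \frac{1+p}{4p^2} \leq \frac{7}{144} < \frac{1}{20}.\]

We claim that $R < \nu_a^2 + \nu_b^2$ unless $\nu_a = \nu_b = 0$. The eigenvalues of the quadratic form $R$ are those of the Gram matrix of the vectors
\[v := \sqrt{\chi}\,(s, 1), \qquad v' := \sqrt{\beta}\,(1,t).\]
So it is enough to check that $|v| < 1$, that $|v'| < 1$, and that $(v \cdot v')^2 < (1-|v|^2)(1-|v'|^2)$. Using $s \leq 2t$ and \eqref{chi bounds}, we find
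\begin{align*}
1 - |v|^2 &= 1 - \chi - \chi s^2 \geq \tfrac12 \chi t^2,\\
1 - |v'|^2 &\geq 1 - 2\beta > \tfrac{9}{10},\\
(v \cdot v')^2 &= \chi \beta (s+t)^2 \leq 9\beta\chi t^2 < \tfrac{9}{20}\chi t^2.
\end{align*}
This proves the claim, and with it the inequality $\sum_j I_j \leq m$.

Suppose now that equality holds. By the claim, $\nu_a = \nu_b = 0$. Equality in \eqref{sum of squares} then forces $A_1^2 = \nu_1^2$, while equality in \eqref{CS} forces $A_1 = B_1$. Hence $\nu_1^2 \cos^2(\Theta/2) = \nu_1^2 = N_1^2 > 0$, and so $\Theta = 0$.
\end{proof}

It remains to show that $S$ minimizes each of the four integrands separately.

\subsection{Slicing by helicoids}

\begin{lemma}\label{I0}
We have $\int_{T \cap K} I_0 \, d\Hm^4 \geq \int_{S \cap K} I_0 \, d\Hm^4$.
\end{lemma}

\begin{proof}
Define
\[\Psi(\zeta_1, \zeta_2, \theta) := (\omega, \zeta_2, \theta), \qquad \omega := \Big(1 - \frac{|\zeta_2|^2}{|\zeta_1|^2}\Big) \zeta_1.\]
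For fixed $b \geq 0$, the function $|\omega| = a - b^2/a$ increases from $0$ to $\infty$ as $a$ runs over $(b,\infty)$, with derivative $1 + t^2$. Thus $\Psi$ is a diffeomorphism from $\Omega$ onto $(\C \setminus \{0\}) \times \C \times S^1_r$, and
\[\det D\Psi = (1+t^2)(1-t^2).\]
Since $\arg \omega = \psi_1$, the slice of $\Psi(S)$ at a fixed $\omega$ is the helicoid of Theorem~\ref{Ros}, rotated about its axis. The slices of $\Psi(E)$ are bounded, because $\Psi$ does not change $\zeta_2$. By \eqref{slice} and Theorem~\ref{Ros},
\[\Hm^2\big(\Psi(T \cap K) \cap (\{\omega\} \times \C \times S^1_r)\big) \geq \Hm^2\big(\Psi(S \cap K) \cap (\{\omega\} \times \C \times S^1_r)\big)\]
for almost every $\omega$. We multiply by $|\omega|^{2p-2}$ and integrate with respect to $\omega \in \C$. By \eqref{coarea}, the left-hand side becomes
\begin{equation}\label{pushed}
\int_{\Psi(T \cap K)} |\omega|^{2p-2}\, |\tilde\nu^\top| \, d\Hm^4,
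\end{equation}
where $\tilde \nu$ is the unit normal to $\Psi(T)$.

We now pull this integral back to $T$. Under $\Psi$, the vector-valued measure $\tilde \nu \, d\Hm^4$ corresponds to $(\det D\Psi)(D\Psi)^{-T}\nu \, d\Hm^4$. Along a level set of $\omega$ we have $(1+t^2)\,da = 2t\,db$. Hence $D\Psi^{-1}$ carries the standard orthonormal frame of a slice to
\[s\,\partial_a + \partial_b, \qquad b^{-1}\partial_{\psi_2}, \qquad r^{-1}\partial_\theta.\]
It follows that \eqref{pushed} is the integral over $T \cap K$ of
\[|\omega|^{2p-2}(1+t^2)(1-t^2)A_0 = a^{2p-2}(1-t^2)^{2p-1}(1+t^2) A_0 = m \kappa A_0.\]
Since $\kappa = c_0B_0$, this function is $I_0$. The same computation applies to $S$.
\end{proof}

\subsection{Slicing by curves}

\begin{lemma}\label{I3}
We have $\int_{T \cap K} I_3 \, d\Hm^4 \geq \int_{S \cap K} I_3 \, d\Hm^4$.
\end{lemma}

\begin{proof}
Each circle $\{(\zeta_1, \zeta_2)\} \times S^1_r$ with $\zeta_2 \neq 0$ meets $S$ exactly once, and the function $m c_3 B_3$ is constant along it. Multiply \eqref{parity} by this function, integrate over $(\zeta_1, \zeta_2)$, and apply \eqref{coarea}.
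\end{proof}

\begin{lemma}\label{I12}
For $j = 1,2$ we have $\int_{T \cap K} I_j \, d\Hm^4 \geq \int_{S \cap K} I_j \, d\Hm^4$.
\end{lemma}

\begin{proof}
Let $a_1 := a$ and $a_2 := b$. Let $S^*$ be the complement of the axis in $S$, and let $O$ be the open subset of $\Omega$ on which $\zeta_2 \neq 0$ and $\Theta \neq \pi$. Set
\[h(\tau) := \big(\cos \tfrac{\tau}{2}\big)^{1/(2p)}, \qquad \tau \in (-\pi, \pi).\]
For $y \in S^*$, let $\gamma_y(\tau)$ be the point obtained from $y$ by first multiplying $\zeta_j$ by $e^{-i\tau/2}$, and then dilating by the factor $1/h(\tau)$. We have $\Theta(\gamma_y(\tau)) = \tau$, and the map $(y,\tau) \mapsto \gamma_y(\tau)$ is a diffeomorphism from $S^* \times (-\pi, \pi)$ onto $O$. Let $P : O \to S^*$ be the corresponding projection.

Each curve $\gamma_y$ meets $S$ exactly once. It tends to infinity at both ends, so its intersection with $E$ is relatively compact in it. Thus \eqref{parity} applies to almost every $\gamma_y$. We integrate it against the function
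\[g := m\, c_j B_j^2 = \frac{4 m\, c_j \ell^2}{a_j^2},\]
which coincides with $I_j$ on $S$. This gives
\begin{equation}\label{counting}
\int_{S^*} g(y)\, \#(T \cap K \cap \gamma_y) \, d\Hm^4(y) \geq \int_{S \cap K} I_j \, d\Hm^4.
\end{equation}

Next we compute the left-hand side. The velocity field of our curves is
\[\xi = -\frac12\, \partial_{\psi_j} + \frac{1}{4p}\tan\tfrac{\Theta}{2}\, (a\partial_a + b\partial_b),\]
so that
\begin{equation}\label{flux}
h(\Theta)^{2p}\, |\xi \cdot \nu| = \tfrac12 a_j A_j.
\end{equation}
For fixed $\tau$, the map $y \mapsto \gamma_y(\tau)$ is the restriction of a map which is linear in $(\zeta_1, \zeta_2)$, fixes $\theta$, and has determinant $h(\tau)^{-4}$. This map preserves the vector fields $\partial_{\psi_j}$ and $a\partial_a + b\partial_b$. At $y$, the first of these has normal component $-2\ell(y)$ and the second is tangent to $S$. In the coordinates $(y,\tau)$, the volume element is therefore
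\[h(\tau)^{-4}\,\ell(y) \, d\Hm^4(y)\, d\tau.\]
By the area formula, the left-hand side of \eqref{counting} equals
\begin{equation}\label{arc integral}
\int_{T \cap K \cap O} h(\Theta)^4\, \Big(\frac{g}{\ell} \circ P\Big)\, |\xi \cdot \nu| \, d\Hm^4.
\end{equation}

The function $g/\ell = 4(m/a_j^2)\, c_j \ell$ depends only on $(a,b)$, and $P$ multiplies $(a,b)$ by $h(\Theta) \leq 1$. The factor $m/a_j^2$ is homogeneous of degree $2p-4$. The factor $c_j \ell$ is nondecreasing under dilations, by Lemma~\ref{chi}. Consequently,
\[h(\Theta)^4\, \Big(\frac{g}{\ell} \circ P\Big) \leq h(\Theta)^{2p}\, \frac{4m\,c_j \ell}{a_j^2}.\]
By \eqref{flux}, the integrand in \eqref{arc integral} is then at most $m\, c_j (2\ell/a_j) A_j = I_j$. Together with \eqref{counting}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
By Lemmas~\ref{pointwise}--\ref{I12},
\[\int_{T \cap K} m \geq \sum_{j=0}^3 \int_{T \cap K} I_j \geq \sum_{j=0}^3 \int_{S \cap K} I_j = \int_{S \cap K} m,\]
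and the last integral is finite. If equality holds, then by Lemma~\ref{pointwise} almost every point of $T$ lies in $S$. Up to a null set we then have $\partial^* E \subset S$ and $T = S \setminus \partial^* E$. Equality of the weighted areas now gives $\Hm^4(\partial^* E) = 0$. Since $\Omega$ is connected and $E$ is bounded, $E$ is a null set.
\end{proof}

\section{Minimality of the cone}\label{section cone}

We now relate $\Sigma_r$ to the problem of Section~\ref{section model}. The identity
\[|z|^4 - |Q(z)|^2 = 4\big(|\re z|^2 |\im z|^2 - (\re z \cdot \im z)^2\big)\]
shows that
\[U := \{z \in \C^k : |Q(z)| < |z|^2\}\]
is the set of points whose real and imaginary parts are linearly independent. These vectors span an oriented $2$-plane $F(z) \subset \R^k$, and so we obtain a smooth map $F$ from $U$ to the Grassmannian $G$ of oriented $2$-planes.

Given $\Pi \in G$, choose a positive orthonormal basis $f_1, f_2$ of $\Pi$, and set $e := (f_1 + if_2)/\sqrt2$. Then $e, \bar e$ is a unitary basis of the complexification $\Pi_\C$, and $Q(e) = 0$. The vector $e$ is determined by $\Pi$ up to a phase. We give $G$ the metric for which the map $e \mapsto \Pi$, defined on $\{|e| = 1,\ Q(e) = 0\}$, is a Riemannian submersion.

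\begin{lemma}\label{fibration}
The map $F$ is a submersion, with fibres
\[F^{-1}(\Pi) = \{\zeta_1 e + \zeta_2 \bar e : |\zeta_2| < |\zeta_1|\}.\]
At the point $z = \zeta_1 e + \zeta_2 \bar e$ we have
\[Q(z) = 2\zeta_1\zeta_2, \qquad JF = (|\zeta_1|^2 - |\zeta_2|^2)^{-(k-2)}.\]
\end{lemma}

\begin{proof}
The real and imaginary parts of $\zeta_1 e + \zeta_2 \bar e$ lie in $\Pi$, and their determinant in the basis $f_1, f_2$ is $(|\zeta_1|^2 - |\zeta_2|^2)/2$. This identifies the fibres. The formula for $Q$ follows from $Q(e) = 0$ and $|e| = 1$.

The tangent space $T_\Pi G$ is isometric to the space of horizontal variations $\eta$ of $e$. This is the orthogonal complement $\Pi_\C^\perp$, which has complex dimension $k-2$ and is invariant under conjugation. The variation $\eta$ moves $z$ by $\zeta_1 \eta + \zeta_2 \bar\eta$, a vector which again lies in $\Pi_\C^\perp$ and hence is orthogonal to the fibre. So the inverse of the restriction of $dF$ to $\Pi_\C^\perp$ is the map $\eta \mapsto \zeta_1 \eta + \zeta_2 \bar \eta$. Its real determinant is $(|\zeta_1|^2 - |\zeta_2|^2)^{k-2}$.
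\end{proof}

\begin{proof}[Proof of Theorem~\ref{helicoid}]
Let $E \subset \C^k \times S^1_r$ be a bounded set of finite perimeter, let $K \supset \bar E$ be bounded and open, and set $T := \Sigma_r + \partial E$. The complement of $U$ is the union of the subspaces $e^{i\tau}\R^k$, so it has dimension $k+1$. Hence the complement of $U \times S^1_r$ is $\Hm^{2k}$-null and can be discarded.

We slice $U \times S^1_r$ by $F$. According to Lemma~\ref{fibration}, each fibre $\Omega_\Pi$ is isometric to $\Omega$, by an isometry which takes $\Sigma_r \cap \Omega_\Pi$ to $S$. Moreover $JF = 1/m$, where $m$ is the weight of Section~\ref{section model} with $p = k-1 \geq 6$. So \eqref{coarea} gives
\begin{equation}\label{reduction}
\Hm^{2k}(T \cap K) \geq \int_{T \cap K} |\nu^\top| \, d\Hm^{2k} = \int_G \int_{T \cap K \cap \Omega_\Pi} m \, d\Hm^4 \, d\Pi.
\end{equation}
Where $Q \neq 0$, the normal to $\Sigma_r$ is parallel to the gradient of $\theta - 2\arg Q$. The gradient of $\arg Q$ at $z$ is $2i\bar z/\overline{Q(z)}$, which lies in $\Pi_\C$ for $\Pi = F(z)$. Thus the normal to $\Sigma_r$ is tangent to the fibres, and \eqref{reduction} holds with equality when $T$ is replaced by $\Sigma_r$.

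By \eqref{slice}, Proposition~\ref{model} applies in almost every fibre. Integrating over $G$, we obtain $\Hm^{2k}(T \cap K) \geq \Hm^{2k}(\Sigma_r \cap K)$. If equality holds, then almost every slice of $E$ is null, and so $E$ is null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In view of Lemma~\ref{structure}, only the minimizing property remains. Let $E$ and $K$ be as in \eqref{minimizing}, and slice by the function $|w|$ on $\R^n \setminus \Gamma$. The level set $\{|w| = r\}$ is isometric to $\C^k \times S^1_r$, and meets $\Sigma$ in $\Sigma_r$. Since $\Sigma$ is invariant under the maps $(z,w) \mapsto (z, \lambda w)$, $\lambda > 0$, its normal is tangent to these level sets. By \eqref{coarea}, \eqref{slice} and Theorem~\ref{helicoid},
\begin{align*}
\Hm^{n-1}\big((\Sigma + \partial E) \cap K\big) &\geq \int_0^\infty \Hm^{n-2}\big((\Sigma_r + \partial E_r) \cap K\big) \, dr\\
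&\geq \int_0^\infty \Hm^{n-2}(\Sigma_r \cap K)\, dr = \Hm^{n-1}(\Sigma \cap K).
\end{align*}
If equality holds, then almost every slice $E_r$ is null, and so $E$ is null.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{all dimensions}]
Take $k = 7$ and consider $\Sigma \times \R^{n-16}$. Slicing by the projection to $\R^{n-16}$ shows, as above, that this hypersurface is minimizing mod~2. Every point of $\{0\} \times \R^{n-16}$ lies on its boundary and is a limit of interior singular points.
\end{proof}

\section{Minimizing sections}\label{section minimizing}

In this section $X = \R^n \setminus \Gamma$ with $n = 2k+2$ and $k \geq 7$. We view the sections of $L$ as real functions of $(z, \sqrt w)$ which are odd in $\sqrt w$. The section
\[f := \im\big(Q(z)\, \overline{\sqrt w}\,\big)\]
vanishes exactly on $\Sigma \setminus \Gamma$, and changes sign across the regular part of this set. So $\mathbf e := f/|f|$ is a parallel unit section over $\R^n \setminus \Sigma$ whose jump set is $\Sigma$.

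\begin{proof}[Proof of Theorem~\ref{sections}]
Let $2B$ be the open ball of radius $2$ about the origin, and define a locally Lipschitz section by
\[v_\varepsilon := \tanh\Big(\frac{\dist(\cdot, \Sigma)}{\varepsilon\sqrt2}\Big)\, \mathbf e.\]
Because $\Sigma$ is a cone, each point of $2B$ has its nearest points of $\Sigma$ in $2B$. By \eqref{parametrisation} and \cite[3.2.39]{Federer69}, the Minkowski content of $\Sigma \cap \overline{2B}$ is equal to its area. The coarea formula therefore gives
\begin{equation}\label{recovery}
\limsup_{\varepsilon \to 0} E_\varepsilon(v_\varepsilon, 2B) \leq 2\sigma\, \Hm^{n-1}(\Sigma \cap 2B).
\end{equation}
Let $u_\varepsilon$ minimize $E_\varepsilon(\,\cdot\,, 2B)$ among the sections in $W^{1,2}_{\mathrm{loc}}(X, L)$ which agree with $v_\varepsilon$ outside $B$. A minimizer exists by the direct method, as in \cite[Section~6]{GL}, and truncation shows that $|u_\varepsilon| \leq 1$. The bound \eqref{recovery} holds for $u_\varepsilon$ as well.

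Consider any sequence $\varepsilon \to 0$. The bundle $L$ is trivial over each ball in $X$, so we can apply there the compactness and lower semicontinuity theorems of Modica and Mortola \cite{Modica}. After passing to a subsequence, $u_\varepsilon$ converges in $L^1(2B)$ to a section $u_0$ of locally bounded variation in $2B \setminus \Gamma$, with $|u_0| = 1$ almost everywhere. Also, $\mu_\varepsilon$ weak*-converges in $2B$ to a measure $\mu$ which is at least $2\sigma$ times the area measure of the jump set $J$ of $u_0$.

Set $E := \{u_0 = -\mathbf e\} \subset \bar B$. Since $\langle u_0, \mathbf e\rangle = 1 - 2 \cdot \mathbf 1_E$, the set $E$ has finite perimeter in $X$, and $J = \Sigma + \partial E$ in $2B$, up to an $\Hm^{n-1}$-null set. As $\Gamma$ has codimension two, $E$ has finite perimeter in $\R^n$. We conclude that
\[2\sigma\, \Hm^{n-1}\big((\Sigma + \partial E) \cap 2B\big) \leq \mu(2B) \leq 2\sigma\, \Hm^{n-1}(\Sigma \cap 2B).\]
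By Theorem~\ref{main}, $E$ is null and both inequalities are equalities. Hence $\mu/2\sigma$ is the area measure of $\Sigma$ in $2B$. The limit does not depend on the subsequence, so the theorem follows.
\end{proof}

\section{Stable sections}\label{section stable}

We now work on $\R^2 \setminus \{0\}$, with polar coordinates $(\rho, \theta)$. Sections of the nontrivial line bundle are functions satisfying $u(\rho, \theta + 2\pi) = -u(\rho, \theta)$. A solution of $\Delta u = u^3 - u$ is stable if
\[\mathcal Q(\varphi) := \int |\nabla \varphi|^2 + (3u^2 - 1)\varphi^2 \geq 0\]
for every $C^1$ section $\varphi$ with compact support in $\R^2 \setminus \{0\}$.

Our solution is built by reflection, like the saddle solution of \cite{DFP}. As in \cite{BPG}, stability will follow from the positivity of certain derivatives. We write $D_\alpha$ for the derivative in the direction $(\cos \alpha, \sin \alpha)$, and set
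\[W := \{0 < \theta < 2\pi/3\}, \qquad W' := \{\pi/3 < \theta < 2\pi/3\}.\]

\begin{lemma}\label{wedge}
There is a solution $v : W \to (0,1)$ of $\Delta v = v^3 - v$ which vanishes on $\partial W$, has bounded gradient, and is symmetric about the ray $\theta = \pi/3$. It satisfies
\begin{equation}\label{monotone}
D_\alpha v \geq 0 \text{ in } W \text{ for } 0 \leq \alpha \leq 2\pi/3, \qquad D_{-\pi/6}\, v \geq 0 \text{ in } W'.
\end{equation}
Moreover, $1 - v$ and $|\nabla v|$ decay exponentially with the distance from $\partial W$.
\end{lemma}

\begin{proof}
The function $g(x) := 3x - x^3$ is increasing on $[0,1]$, with $g(0) = 0$ and $g(1) = 2$. Set $v_0 := 1$, and let $v_{j+1}$ be the bounded solution of
\[-\Delta v_{j+1} + 2v_{j+1} = g(v_j) \text{ in } W, \qquad v_{j+1} = 0 \text{ on } \partial W.\]
By the maximum principle, $0 \leq v_{j+1} \leq v_j \leq 1$, and each $v_j$ is symmetric. Since $W$ is convex, comparison with solutions on half-planes gives $v_{j+1} \leq C\dist(\cdot, \partial W)$. Hence the gradients are uniformly bounded.

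We prove \eqref{monotone} for $v_j$ by induction. The bounded function $D_\alpha v_{j+1}$ satisfies
\[(-\Delta + 2)D_\alpha v_{j+1} = g'(v_j)D_\alpha v_j.\]
The inward normals to $\partial W$ have angles $\pi/2$ and $\pi/6$. So for $0 \leq \alpha \leq 2\pi/3$ this function is nonnegative on $\partial W \setminus \{0\}$. For $\alpha = -\pi/6$ it is nonnegative on the ray $\theta = 2\pi/3$, and vanishes on the ray $\theta = \pi/3$ by symmetry. In both cases the maximum principle completes the induction.

Let $v := \lim v_j$. On every sufficiently large disc in $W$ there is a positive solution of $\Delta u = u^3 - u$ with zero boundary values, which is less than $1$ and exceeds $1/2$ at the centre. By induction, it lies below every $v_j$. Thus $v \geq 1/2$ far from $\partial W$, and $0 < v < 1$ by the strong maximum principle. The exponential decay follows from the equation $\Delta(1-v) = v(1+v)(1-v)$ and interior estimates.
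\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
Extend $v$ to all $\theta \in \R$ by repeated odd reflection, and call the result $u$. Then $u(\rho, \theta + 2\pi/3) = -u(\rho, \theta)$, so $u$ is a critical section whose nodal set consists of three half-lines. It is odd about $\theta = 0$ and even about $\theta = \pi$.

We claim that $\partial_{x_1} u \geq 0$ and $\partial_{x_2} u \geq 0$ for $0 < \theta < \pi$. In $W$ this is contained in \eqref{monotone}. The reflection $\mathcal R$ across the ray $\theta = 2\pi/3$ maps the sector $\{2\pi/3 < \theta < \pi\}$ to $W'$. In that sector $u = -v \circ \mathcal R$, and hence
\[D_\alpha u = (D_{\pi/3 - \alpha}\, v) \circ \mathcal R.\]
Taking $\alpha = 0$ and $\alpha = \pi/2$, the claim follows from \eqref{monotone}.

Both derivatives solve the linearized equation, and neither vanishes identically. Furthermore, $\partial_{x_1} u$ is even about $\theta = \pi$ and $\partial_{x_2} u$ is even about $\theta = 0$. By the strong maximum principle,
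\[\partial_{x_1} u > 0 \text{ in } \{0 < \theta < 2\pi\}, \qquad \partial_{x_2} u > 0 \text{ in } \{-\pi < \theta < \pi\}.\]
It follows that $\mathcal Q$ is nonnegative on the space $W^{1,2}_0$ of each of these two slit planes.

Given a test section $\varphi$, write $\varphi = \varphi_+ + \varphi_-$, where $\varphi_\pm(\rho, \theta) := \frac12(\varphi(\rho, \theta) \pm \varphi(\rho, -\theta))$. The section $\varphi_-$ vanishes on the ray $\theta = 0$. The section $\varphi_+$ vanishes on the ray $\theta = \pi$, because $\varphi(\rho, -\pi) = -\varphi(\rho, \pi)$. Since $u^2$ is even in $\theta$, we obtain
\[\mathcal Q(\varphi) = \mathcal Q(\varphi_+) + \mathcal Q(\varphi_-) \geq 0.\]
Thus $u$ is stable.

Finally, for $(x,x') \in \R^2 \times \R^{n-2}$, set $u_\varepsilon(x,x') := u(x/\varepsilon)$. These sections are critical for $E_\varepsilon$, and they are stable by Fubini's theorem. By Lemma~\ref{wedge} their energies are locally bounded, and the sets $\{|u_\varepsilon| \leq 1/2\}$ converge to three half-hyperplanes. By the compactness theorem \cite[Theorem~1.1]{GL}, the union of these half-hyperplanes is the support of any limit of the energy measures.
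\end{proof}

\end{document}
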